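# Uniform stability of higher rank lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every irreducible higher rank lattice is uniformly flexibly stable in permutations, as conjectured by Avni and Meiri. We also classify the finite-dimensional approximate unitary representations of these lattices in every unitarily invariant norm: each is close to a representation of a canonical central extension. This answers the Ulam stability question of Burger, Ozawa and Thom positively whenever there is no Hermitian factor, for instance for all lattices in $\mathrm{SL}_3(\mathbb R)$. With a Hermitian factor, Ulam stability is equivalent to a known consequence of the congruence subgroup property. All estimates are linear.

## 1. Introduction

The *defect* of a map $\varphi$ from a group $\Gamma$ to a metric group is the supremum of the distances from $\varphi(\gamma)\varphi(\gamma')$ to $\varphi(\gamma\gamma')$. The group $\Gamma$ is *Ulam stable* if maps $\Gamma\to\mathrm U(n)$ of small operator norm defect are uniformly close to representations, with bounds independent of $n$. Kazhdan [Ka] proved that amenable groups are Ulam stable.

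### Previous results

**Unitary groups.** Burger, Ozawa and Thom [BOT] asked whether irreducible higher rank lattices are Ulam stable. They proved this for $\mathrm{SL}_k(\mathcal O_S)$, $k\ge3$, using bounded generation. Gamm treated $\mathrm{SL}_2(\mathcal O_S)$ when there are infinitely many units (see [GLMR]).

The best general result is due to Glebsky, Lubotzky, Monod and Rangarajan [GLMR]. They prove stability in submultiplicative norms when every simple factor of the ambient group has their Property-$G(\mathcal Q_1,\mathcal Q_2)$. This excludes all groups with a rank one factor, as well as $\mathrm{SL}_3(\mathbb R)$ and $\mathrm{SO}(k,2)$. They raise the possibility that the property is necessary (see also [EK]), and they leave flexible Hilbert–Schmidt stability open.

**Symmetric groups.** Becker and Chapman [BC] proved uniform flexible stability in permutations for amenable groups and for $\mathrm{SL}_k(\mathcal O)$, $k\ge3$. Avni and Meiri [AM, §1.2] proved it, assuming the Generalized Riemann Hypothesis, for certain anisotropic spin groups in at least 17 variables. They conjectured it for all higher rank $S$-arithmetic groups.

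### Results

Throughout, $G=\prod_iG_i$ is a finite product with $G_i=\mathbf G_i(k_i)$. Here $k_i$ is a local field of any characteristic, and $\mathbf G_i$ is a connected, simply connected, absolutely almost simple, isotropic $k_i$-group. We assume
$$r=\sum_i\operatorname{rank}_{k_i}\mathbf G_i\ge2.$$
The lattice $\Gamma<G$ is *irreducible*, meaning that $G_i\Gamma$ is dense in $G$ for every $i$. The letter $C$ denotes constants depending only on $G$.

**Theorem 1.** *Suppose $\varphi:\Gamma\to\mathrm{Sym}(n)$ satisfies*
$$\#\{i:\varphi(\gamma)\varphi(\gamma')i\ne\varphi(\gamma\gamma')i\}\le\varepsilon n\qquad(\gamma,\gamma'\in\Gamma).$$
*Then there are $d$ with $n\le d\le(1+C\varepsilon)n$ and a homomorphism $\psi:\Gamma\to\mathrm{Sym}(d)$ such that*
$$\#\{i\le n:\psi(\gamma)i\ne\varphi(\gamma)i\}\le C\varepsilon n\qquad(\gamma\in\Gamma).$$

By strong approximation, this applies to the $S$-congruence subgroups of every simply connected almost simple group of $S$-rank at least two over a global field. It therefore proves the Avni–Meiri conjecture. (Irreducibility is implicit in the conjecture, since groups surjecting onto a nonabelian free group are unstable [BC].)

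Let $\|\cdot\|$ be any unitarily invariant norm on the finite rank operators of $\ell^2$, and let $\nu(k)$ be the norm of a projection of rank $k$. Let
$$1\to\Pi\to\tilde G\to G\to1$$
be the universal topological central extension, and let $\tilde\Gamma$ be the preimage of $\Gamma$. We write $g$ for the image of $\tilde g\in\tilde G$. In §2 we define a word length $\ell\ge1$ on $\tilde G$. Every element of $G$ has a lift of length at most a constant $L=L(G)$.

**Theorem 2.** *If $\varphi:\Gamma\to\mathrm U(n)$ has defect at most $\varepsilon$ in $\|\cdot\|$, then there are $d\ge n$ with $\nu(d-n)\le C\varepsilon$ and a representation $\rho:\tilde\Gamma\to\mathrm U(d)$ such that*
$$\|\rho(\tilde\gamma)-\varphi(\gamma)\oplus1_{d-n}\|\le C\varepsilon\,\ell(\tilde\gamma)\qquad(\tilde\gamma\in\tilde\Gamma).$$

Whether the central extension can be removed depends on the following condition.

> **(D)** There is $m\ge1$ such that every finite-dimensional unitary representation of $\tilde\Gamma$ is trivial on $\Pi^m=\{z^m:z\in\Pi\}$.

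**Theorem 3.** *(a) If (D) holds, then in Theorem 2 one can find a representation $\psi:\Gamma\to\mathrm U(d)$ with*
$$\sup_\gamma\|\psi(\gamma)-\varphi(\gamma)\oplus1\|\le C(G,m)\,\varepsilon .$$

*(b) If (D) fails, there are maps $\varphi_k:\Gamma\to\mathrm U(n_k)$ with operator norm defects tending to $0$ such that*
$$\sup_\gamma\|\psi(\gamma)-\varphi_k(\gamma)\oplus1\|_{\rm HS}\ge\tfrac12\sqrt{n_k}$$
*for all $d\ge n_k$ and all representations $\psi:\Gamma\to\mathrm U(d)$.*

For the operator norm and the Schatten norms, $\nu(1)=1$, so $d=n$ when $\varepsilon$ is small. For the normalized Hilbert–Schmidt norm $n^{-1/2}\|\cdot\|_{\rm HS}$ we get $d\le(1+C\varepsilon^2)n$. Thus **Ulam stability, uniform flexible Hilbert–Schmidt stability and (D) are equivalent.** Condition (D) holds in the following cases.

1. **$G$ has no real factor of Hermitian type.** Then $\Pi$ is finite. This covers all lattices in $\mathrm{SL}_3(\mathbb R)$ and all irreducible lattices in $\mathrm{SL}_2(\mathbb C)^2$ or $\mathrm{SL}_2(\mathbb Q_p)\times\mathrm{SL}_2(\mathbb Q_q)$. In particular, Property-$G(\mathcal Q_1,\mathcal Q_2)$ is not necessary.

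2. **$\Gamma$ has the congruence subgroup property.** By Deligne's theorem [De, Ra] and the finiteness of the metaplectic kernel [PR1], $\Pi$ then has finite image in the profinite completion of $\tilde\Gamma$. Since $\tilde\Gamma$ is finitely generated, this is equivalent to (D) by Malcev's theorem. This covers all non-uniform lattices with a Hermitian factor and all lattices in $\mathrm{Sp}_{2g}(\mathbb R)$, $g\ge2$; see [PR2].

We do not prove (D) for those cocompact lattices with a Hermitian factor whose congruence subgroup problem is open. By Theorem 3(b), any proof of their Ulam stability would establish (D) for them. The proofs of Theorems 1–3 do not use the congruence subgroup property.

In §9 we pass to finite index overgroups. This includes irreducible lattices in all connected linear semisimple Lie groups of higher rank without compact factors.

### Method

Like Conant, Hrushovski and Pillay [CHP], we apply Kazhdan's theorem at the outset. The rest of the argument then concerns exact homomorphisms, to which classical rigidity theorems apply directly. In [CHP] this leads, through Jordan's theorem, to Turing's theorem on finite approximations of Lie groups.

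Our group is not amenable. We therefore induce $\varphi$ to $G$ and make it exact on finitely many solvable subgroups, one for each Weyl chamber. Mautner's lemma makes these exact representations compatible. In rank at least two, they then generate a central extension of $G$.

Induction, amenable parabolic subgroups and Mautner's lemma are used cohomologically in [BM, MS, GLMR]. Lemmas 7 and 8 adapt the dilation proof of Kazhdan's theorem from [DOT]. The Bruhat argument in Proposition 11 is Steinberg's [St]. Steinberg relations were used for cocycle rigidity in [DK].

## 2. Preliminaries

### Norms and unitary representations

The norm $\|\cdot\|$ depends only on singular values, so it applies to finite rank operators between any separable Hilbert spaces. Extend it to compact operators by $\|x\|=\sup_p\|px\|\in[0,\infty]$, with $p$ ranging over finite rank projections. It is lower semicontinuous for the Hilbert–Schmidt norm.

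The word *contraction* always refers to the operator norm. We use the following standard facts [Bh, Chapters IV and IX]:

- $\|axb\|\le\|x\|$ for contractions $a,b$, and $\|x^*\|=\|x\|$;
- $\|x^*x\|=\|xx^*\|$, and $0\le x\le y$ implies $\|x\|\le\|y\|$;
- $\|x^*y\|\le\frac12(\|x^*x\|+\|y^*y\|)$.

A contraction $j$ is *$\delta$-unitary* if $\|1-j^*j\|\le\delta$ and $\|1-jj^*\|\le\delta$.

**Lemma 4.** *Let $\rho_0$ be a unitary representation of a group on a finite-dimensional space $E$, and let $j:\mathbb C^n\to E$ be $\delta$-unitary. There are $d\ge n$ with $\nu(d-n)\le\delta$ and a unitary representation $\rho$ on $\mathbb C^d$ such that*
$$\|\rho(g)-u\oplus1\|\le\|\rho_0(g)j-ju\|+4\delta$$
*for all group elements $g$ and all $u\in\mathrm U(n)$.*

*Proof.* If $\dim E<n$, add a trivial representation to make $\dim E=n$. Then $j$ remains $\delta$-unitary, because $\|1-jj^*\|=\|1-j^*j\|$ for square matrices. So assume $d=\dim E\ge n$.

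Write $j=v|j|$ with $v$ an isometry. Then $\|v-j\|\le\delta$, and $\nu(d-n)=\|1-vv^*\|\le\delta$. Identify $v$ with the standard inclusion. The estimate follows from
$$\rho_0(g)-u\oplus1=(\rho_0(g)v-vu)v^*+(\rho_0(g)-1)(1-vv^*).\qquad\square$$

We use two elementary principles for unitary representations.

- *Fixed vectors.* The closed convex hull of an orbit contains a fixed vector, namely its element of least norm.
- *Mautner's lemma.* In a continuous representation, if $a\xi=\xi$ and $a^kua^{-k}\to e$, then $u\xi=\xi$. Indeed, $u\xi-\xi$ has the same length as $a^kua^{-k}\xi-\xi$.

### The structure of $G$

Choose maximal split tori in the $\mathbf G_i$, and elements $\varpi_i\in k_i^\times$ with $|\varpi_i|<1$. Evaluating the cocharacters of these tori at the $\varpi_i$ gives a discrete subgroup $\Lambda\cong\mathbb Z^r$ of $G$. Let $N\le G$ be the product of the normalizers of the tori.

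Let $\Sigma$ be the set of indivisible relative roots of all the factors. Let $U_\alpha$ be the root group of $\alpha\in\Sigma$; it includes the group of $2\alpha$ when $2\alpha$ is a root. Elements of the groups $U_\alpha$ are called *root elements*. Each $\alpha$ defines a nonzero homomorphism $\langle\alpha,\cdot\rangle:\Lambda\to\mathbb Z$.

The following facts are standard [Bo, §§20–21; Ma, §§I.1.5, I.2.3].

**(G1)** If $a\in\Lambda$ and $\langle\alpha,a\rangle>0$, then $a^kua^{-k}\to e$ uniformly on compact subsets of $U_\alpha$. If $\langle\alpha,a\rangle=0$, then $a$ centralizes $U_\alpha$. The group $N$ normalizes $\Lambda$ and permutes the root groups through the Weyl group. The quotient $N/\Lambda$ is compact.

**(G2)** For a positive system $P\subset\Sigma$, the group $U_P=\langle U_\alpha:\alpha\in P\rangle$ is closed and nilpotent, and is the product of these root groups. We have $G=U_PNU_P$ and $N\cap U_P=\{e\}$. If $\alpha$ is simple for $P$ and $R=\langle U_\beta:\beta\in P\setminus\{\alpha\}\rangle$, then $U_P=U_\alpha\ltimes R$ and $U_{s_\alpha P}=U_{-\alpha}\ltimes R$.

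**(G3)** The group $G_\alpha=\langle U_\alpha,U_{-\alpha}\rangle$ is perfect. The group $N_\alpha=N\cap G_\alpha$ has image $\{1,s_\alpha\}$ in the Weyl group, and
$$G_\alpha=U_\alpha N_\alpha U_\alpha=U_\alpha N_\alpha U_{-\alpha}.$$

**(G4)** If $a\in\Lambda$ has nontrivial $i$-th component, the groups $U_\alpha$ with $\langle\alpha,a\rangle\ne0$ generate a group containing $G_i$. In particular, root elements generate $G$.

By Mautner's lemma, (G4) and irreducibility, **every $a\in\Lambda\setminus\{e\}$ acts ergodically on $X=G/\Gamma$.**

For each $\alpha$, fix $t_\alpha\in N_\alpha$ inducing $s_\alpha$. Choose $b\in\Lambda$ with $\langle\alpha,b\rangle>0$, and put $a_\alpha=[b,t_\alpha]=bt_\alpha b^{-1}t_\alpha^{-1}$. Then
$$a_\alpha\in\Lambda\cap G_\alpha,\qquad\langle\alpha,a_\alpha\rangle>0.$$

**Lemma 5.** *There is $L$ such that every element of $G$ is a product of $L$ root elements.*

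*Proof.* The set of products of $k$ root elements is $\sigma$-compact. By Baire's theorem one of these sets has interior, so word length is bounded on compact sets.

Conjugation by $\Lambda$ preserves word length, so length is bounded on each subgroup $\{[b,t_\alpha]:b\in\Lambda\}$ of $\Lambda$. The product of these finitely many subgroups has finite index in $\Lambda$. Hence length is bounded on $\Lambda$, then on $N$ by (G1), and then on $G$ by (G2). $\square$

### The central extension

We use two known facts about $\tilde G$.

**(E1)** The group $\tilde G$ is perfect, locally compact and second countable. The kernel $\Pi$ is discrete and finitely generated, and it is finite if $G$ has no Hermitian factor. Every continuous projective unitary representation of $G$ on a separable Hilbert space lifts to a continuous unitary representation of $\tilde G$.

For an archimedean factor, $\tilde G_i$ is the universal cover and the lifting is Bargmann's theorem [Va]. For the other factors see [Mo, PRa]. Lifts for different factors commute, because the factors are perfect.

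**(E2)** Every homomorphism $\Pi\to\mathbb R$ extends to a continuous homogeneous quasimorphism of $\tilde G$ [BIW, §7]. This is needed only for Theorem 3(b).

The group $G$ acts on $\tilde G$ by conjugation, written ${}^g\tilde h$. Each $u\in U_\alpha$ has a unique lift $\tilde u$ satisfying
$${}^{a_\alpha^k}\tilde u\to e\qquad(k\to\infty).$$
Uniqueness holds because $\Pi$ is central. For existence, take a continuous local section $s$ of $\tilde G\to G$ with $s(e)=e$. Near $e$ it commutes with conjugation by $a_\alpha$. So the sequence ${}^{a_\alpha^{-k}}s(a_\alpha^kua_\alpha^{-k})$ is eventually constant, and its limit is the required lift.

By uniqueness, $u\mapsto\tilde u$ is a $\Lambda$-equivariant homomorphism. It agrees with $s$ near $e$, so it is continuous. The subgroup generated by all the $\tilde u$ surjects onto $G$, so it contains $[\tilde G,\tilde G]=\tilde G$.

Define $\ell(\tilde g)$ to be the least $k\ge1$ such that $\tilde g$ is a product of $k$ of these lifts. The function $\ell$ is Borel, symmetric, subadditive and invariant under conjugation by $\Lambda$.

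By Lemma 5 there is a Borel section $\tilde\sigma:X\to\tilde G$ with $\ell\circ\tilde\sigma\le L$. To get one, multiply any Borel section by the first suitable element of the countable group $\Pi$. Put
$$\tilde c(\tilde g,x)=\tilde\sigma(gx)^{-1}\tilde g\,\tilde\sigma(x)\in\tilde\Gamma,$$
and let $c(g,x)\in\Gamma$ be its image. Then $c(gh,x)=c(g,hx)c(h,x)$. By continuity of translation in $L^1(G)$, the measure of $\{x:c(g,x)\ne e\}$ tends to $0$ as $g\to e$.

## 3. Kazhdan's theorem for the induced map

A *bundle* is a space $E=L^2(X,\mathcal H)$ with $\mathcal H$ separable. Its *rank* is $\dim\mathcal H$. A bounded operator $T$ between bundles *covers* $g\in G$ if $Tf=(f\circ g^{-1})T$ for all $f\in L^\infty(X)$. Equivalently,
$$(T\xi)(gx)=T(x)\xi(x)$$
for a bounded measurable field of operators $T(x)$. For fields of compact operators we put
$$\|T\|=\operatorname*{ess\,sup}_x\|T(x)\|.$$
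The norm inequalities of §2 remain valid. Operators covering $e$ are called *bundle maps*. The range of a field of projections of constant rank is again a bundle.

For a closed subgroup $H\le G$, an *$H$-bundle* $(E,\theta)$ is a bundle with a strongly continuous unitary representation $\theta$ of $H$ in which $\theta(h)$ covers $h$.

Given two $H$-bundles, $H$ acts unitarily by $T\mapsto\theta'(h)T\theta(h)^{-1}$ on the Hilbert space $\mathcal L(E,E')$ of square-integrable fields of Hilbert–Schmidt operators. For bundles of finite rank this action is continuous, as one sees by applying the operators to constant sections. Conditions such as $\|T-T_0\|\le\delta$, or $0\le T\le1$, or being a contraction, define closed convex subsets of $\mathcal L(E,E')$.

Fix $\varphi:\Gamma\to\mathrm U(n)$ of defect at most $\varepsilon$. Note that $\|\varphi(e)-1\|\le\varepsilon$. On $E_0=L^2(X,\mathbb C^n)$, let $\Phi(g)$ be the unitary covering $g$ with field $\varphi(c(g,x))$. Then
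$$\|\Phi(g)\Phi(h)-\Phi(gh)\|\le\varepsilon\qquad(g,h\in G).\tag{1}$$

A *$\delta$-model on $H$* is an $H$-bundle $(E,\theta)$ of finite rank, together with a $\delta$-unitary bundle map $J:E_0\to E$, such that
$$\|\theta(h)J-J\Phi(h)\|\le\delta\qquad(h\in H).$$

**Lemma 7.** *Let $H$ act ergodically on $X$. Let $(F,\theta)$ be an $H$-bundle of any rank, and let $V:E_0\to F$ be an isometric bundle map with $\|V^*\theta(h)V-\Phi(h)\|\le\delta$ for all $h\in H$. Then there is a $9\delta$-model on $H$.*

*Proof.* Put $p=VV^*$, $p_h=\theta(h)p\theta(h)^*$ and $K_h=V^*\theta(h)V$. The contraction $K_h$ is $2\delta$-unitary. We have
$$V^*(1-p_h)V=1-K_hK_h^*.$$
Also $(1-p)p_h(1-p)=yy^*$ for $y=(1-p)\theta(h)V$, and $y^*y=1-K_h^*K_h$.

Take an $H$-fixed element $A$ of the closed convex hull of the $p_h$ in $\mathcal L(F,F)$. By the identities above,
$$0\le A\le1,\qquad\|V^*(1-A)V\|\le2\delta,\qquad\|(1-p)A(1-p)\|\le2\delta.$$

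Let $Q=1_{[1/2,1]}(A)$. It commutes with $\theta(H)$. Its rank is finite because $A(x)$ is compact, and constant by ergodicity. Put $E=QF$ and $J=QV$. From $1-Q\le2(1-A)$ and $Q\le2A$ we get
$$\|1-J^*J\|\le4\delta,\qquad\|Q-JJ^*\|=\|Q(1-p)Q\|=\|(1-p)Q(1-p)\|\le4\delta.$$

With $y'=(1-Q)V$,
$$\|K_h-J^*\theta(h)J\|=\|y'^*\theta(h)y'\|\le\|y'^*y'\|\le4\delta.$$
Therefore
$$\theta(h)J-J\Phi(h)=(Q-JJ^*)\theta(h)J+J\big(J^*\theta(h)J-\Phi(h)\big)$$
has norm at most $9\delta$. $\square$

**Lemma 8.** *For every positive system $P$ there is a $9\varepsilon$-model on $H=\Lambda U_P$.*

*Proof.* The group $H$ is solvable, so there is a right invariant mean $\mathbb M$ on all bounded functions on $H$. Define, in the weak sense,
$$K(h)=\mathbb M_q\big[\Phi(q)^*\Phi(qh)\big].$$
This is a contraction covering $h$. Its field lies in the closed convex hull, in $L^2(X,M_n)$, of the fields
$$x\mapsto\varphi(c(q,hx))^*\,\varphi\big(c(q,hx)c(h,x)\big).$$
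Hence $\|K(h)-\Phi(h)\|\le\varepsilon$, and the field of $K(h)$ equals $1$ wherever $c(h,x)=e$. It follows that $K(e)=1$ and that $K(h)\to1$ strongly as $h\to e$.

By invariance, $K(h^{-1}h')=\mathbb M_q[\Phi(qh)^*\Phi(qh')]$, so $K$ is positive definite. Naimark's dilation theorem gives a unitary representation $\theta$ of $H$ on a space $F$ and an isometry $V:E_0\to F$ with $K(h)=V^*\theta(h)V$. We may assume that the vectors $\theta(h)V\xi$ span a dense subspace. Continuity of $K$ at $e$ makes $\theta$ strongly continuous, and then $F$ is separable.

For $f\in L^\infty(X)$ define
$$f\cdot\theta(h)V\xi=\theta(h)V\big((f\circ h)\xi\big).$$
When $|f|=1$ this preserves inner products, because $K(h'^{-1}h)$ covers $h'^{-1}h$. By linearity it defines a $*$-representation of $L^\infty(X)$. This representation is normal, because it is normal on each of the spanning invariant subspaces $\theta(h)VE_0$.

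Thus $F$ is a direct integral over $X$, the operator $\theta(h)$ covers $h$, and $V$ covers $e$. The fibre dimension is constant by ergodicity. Now apply Lemma 7. $\square$

## 4. One bundle for all Weyl chambers

**Proposition 9.** *There are a bundle $E$, a map $J:E_0\to E$ and representations $\theta_P$ such that $(E,\theta_P,J)$ is a $C\varepsilon$-model on $\Lambda U_P$ for every $P$. All the $\theta_P$ agree on $\Lambda$. If $\alpha\in P\cap P'$, then $\theta_P$ and $\theta_{P'}$ agree on $U_\alpha$.*

*Proof.* We add the positive systems one at a time. Suppose $E$ and $J$ give $\delta$-models for some of them, with a common restriction $\theta$ to $\Lambda$ and with $\delta\ge9\varepsilon$. By Lemma 8, let $(E',\theta',J')$ be a $\delta$-model for another system $P'$.

The map $T_0=J'J^*$ is $2\delta$-unitary and satisfies
$$\|\theta'(a)T_0\theta(a)^{-1}-T_0\|\le2\delta\qquad(a\in\Lambda).$$
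The fixed vector principle gives a $\Lambda$-equivariant contractive bundle map $T$ with $\|T-T_0\|\le2\delta$. This map is $6\delta$-unitary.

Let $T=w|T|$ be the polar decomposition, and put $p=w^*w$. The partial isometry $w$ is a $\Lambda$-equivariant bundle map. Since $1-p\le1-T^*T$ and $1-|T|\le1-T^*T$, we obtain
$$\|1-p\|\le6\delta,\qquad\|w-T\|\le6\delta,\qquad\|wJ-J'\|\le9\delta.$$

The projections $p$ and $ww^*$ commute with the $\Lambda$-actions. By Mautner's lemma in $\mathcal L(E,E)$ and $\mathcal L(E',E')$, the projection $p$ commutes with all the earlier $\theta_P$, and $ww^*$ commutes with $\theta'$.

Replace $E$ by $pE$ and $J$ by $pJ$, which is $7\delta$-unitary. Restrict the earlier $\theta_P$ to $pE$, and put $\theta_{P'}=w^*\theta'w$. This representation agrees with $\theta$ on $\Lambda$, and
$$\|\theta_{P'}(h)pJ-pJ\Phi(h)\|\le\|\theta'(h)wJ-wJ\Phi(h)\|\le19\delta.$$
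So each step multiplies $\delta$ by at most $19$. The number of steps depends only on $G$.

Finally, let $\alpha\in P\cap P'$. The identity map $(E,\theta_P)\to(E,\theta_{P'})$ is $\Lambda$-equivariant. By Mautner's lemma for $\Lambda U_\alpha$, it is $U_\alpha$-equivariant. $\square$

We may now write $\theta(a)$ for $a\in\Lambda$, and $\theta(u)$ for root elements $u$, without specifying $P$.

## 5. Assembling a representation of $\tilde G$

This section contains no approximations. It is where the assumption $r\ge2$ is used.

**Lemma 10.** *Let $a\in\Lambda\setminus\{e\}$.*

*(i) The bundle maps $E\to E$ commuting with a given unitary covering $a$ form a finite-dimensional space.*

*(ii) A bundle map commuting with $\theta(a)$ commutes with $\theta(u)$ for every root element $u$.*

*Proof.* (i) For two such maps $T,T'$, the function $x\mapsto\operatorname{Tr}(T(x)^*T'(x))$ is $a$-invariant, hence constant. So an orthonormal family of them is orthonormal in almost every fibre. It therefore has at most $(\operatorname{rank}E)^2$ members.

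(ii) Let $u\in U_\alpha$. If $\langle\alpha,a\rangle\ne0$, apply Mautner's lemma to $a$ or $a^{-1}$.

Otherwise $\Lambda U_\alpha$ commutes with $a$. It then acts by conjugation on the bundle maps commuting with $\theta(a)$. By (i), this is a continuous finite-dimensional unitary representation. In it, $u$ is conjugate to the elements $a_\alpha^kua_\alpha^{-k}$, whose images tend to the identity in norm. So $u$ acts trivially. $\square$

Let $\mathcal G\le G\times\mathrm U(E)$ be generated by the pairs $(u,\theta(u))$, with $u$ a root element. Let $\mathcal G_\alpha$ be the subgroup generated by the pairs with $u\in U_{\pm\alpha}$. If $(g,T)\in\mathcal G$, then $T$ covers $g$. So the kernel $\mathcal K$ of the surjection $\mathcal G\to G$ is a group of bundle maps.

Since $r\ge2$, for each $\alpha$ there is $b_\alpha\in\Lambda\setminus\{e\}$ with $\langle\alpha,b_\alpha\rangle=0$. By (G1), $\theta(b_\alpha)$ commutes with all operators coming from $\mathcal G_\alpha$.

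**Proposition 11.** *The group $\mathcal K$ is central in $\mathcal G$.*

*Proof.* Let $\mathcal Z$ be the intersection of $\mathcal K$ with the centre of $\mathcal G$, and put $\bar G=\mathcal G/\mathcal Z$. Lemma 10(ii), applied to $b_\alpha$, gives $\mathcal K\cap\mathcal G_\alpha\subset\mathcal Z$. So the image $\bar G_\alpha$ of $\mathcal G_\alpha$ projects isomorphically onto $G_\alpha$.

Each $U_P$ also lifts isomorphically to $\bar G$, through $\theta_P$. All these lifts agree on root elements, and we denote them by bars. Let $\bar N$ be the group generated by the $\bar N_\alpha$.

*Step 1. For $\bar t\in\bar N$ with image $t$, and for $u\in U_\beta$,*
$$\bar t\,\bar u\,\bar t^{-1}=\overline{tut^{-1}}.\tag{2}$$

It suffices to take $\bar t\in\bar N_\alpha$. If $\beta=\pm\alpha$, this is an identity in $\bar G_\alpha\cong G_\alpha$. Otherwise choose a positive system $P$ containing $\beta$ in which $\alpha$ is simple, and let $R$ be as in (G2). The lifts of $U_P$ and $U_{s_\alpha P}$ agree on $R$. So conjugation by $\bar U_{\pm\alpha}$ preserves $\bar R$ and lifts the conjugation action on $R$. The same then holds for $\bar G_\alpha$, which gives (2).

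*Step 2. Fix $P$ and write $U=U_P$. Then $\bar G=\bar U\bar N\bar U$.*

By (2), the groups $\bar G_\alpha$ with $\alpha$ simple generate $\bar G$. So it suffices to show that they preserve $\bar U\bar N\bar U$ under left multiplication. Given $\bar t\in\bar N$, choose the sign so that $t^{-1}U_{\pm\alpha}t\subset U$. By (G2), (G3) and Step 1,
$$\bar G_\alpha\bar U\bar t\,\bar U=\bar R\,\bar G_\alpha\bar t\,\bar U=\bar R\,\bar U_\alpha\bar N_\alpha\bar U_{\pm\alpha}\bar t\,\bar U\subset\bar U\bar N\bar U.$$

*Step 3. Conclusion.*

Suppose $\bar u\bar t\bar u'$ maps to $e\in G$. Then $t\in N\cap U=\{e\}$ and $u'=u^{-1}$. By (2), $\bar t$ is central. Hence $\mathcal K/\mathcal Z$ is central in $\bar G$.

For $k\in\mathcal K$, the map $g\mapsto[k,g]$ is therefore a homomorphism from $\mathcal G$ to the abelian group $\mathcal Z$. It factors through $\bar G$, which is generated by the perfect groups $\bar G_\alpha$. So it is trivial. $\square$

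**Proposition 12.** *There is a continuous unitary representation $\pi$ of $\tilde G$ on $E$ with $\pi(\tilde u)=\theta(u)$ for every root element $u$.*

*Proof.* By Proposition 11 and Lemma 10(i), $\mathcal K$ spans a finite-dimensional commutative $*$-algebra. So $E$ is a finite orthogonal sum of nonzero $\mathcal G$-invariant subspaces $E^{(j)}$, on each of which $\mathcal K$ acts by scalars.

We obtain homomorphisms $G\to\mathrm{PU}(E^{(j)})$. Their graphs are $\sigma$-compact, because $\theta$ is continuous on each root group. They are therefore Borel, hence continuous by the Banach–Pettis theorem. Lift them to $\tilde G$ by (E1), and let $\pi$ be the direct sum of the lifts.

Fix $u\in U_\alpha$, and choose $T$ with $(a_\alpha,T)\in\mathcal G_\alpha$. The bundle map $T^{-1}\theta(a_\alpha)$ commutes with $\theta(b_\alpha)$. By Lemma 10(ii) it commutes with $\theta(U_\alpha)$. Thus, in the strong topology,
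$$T^k\theta(u)T^{-k}=\theta(a_\alpha^kua_\alpha^{-k})\to1.$$

On $E^{(j)}$, the operator $T$ is a scalar multiple of $\pi(\tilde a_\alpha)$, for any lift $\tilde a_\alpha$. So the definition of $\tilde u$ gives $T^k\pi(\tilde u)T^{-k}\to1$ there as well. On $E^{(j)}$ we have $\pi(\tilde u)=\lambda\theta(u)$ for some scalar $\lambda$, and the two limits force $\lambda=1$. $\square$

## 6. Proof of Theorem 2

The elements $\tilde u$ generate $\tilde G$, so $\pi(\tilde g)$ covers $g$ for every $\tilde g$. Proposition 9, inequality (1) and induction on word length give
$$\|\pi(\tilde g)J-J\Phi(g)\|\le C\varepsilon\,\ell(\tilde g).$$

Apply Mackey's imprimitivity theorem [Va] over $X=\tilde G/\tilde\Gamma$. After conjugating by a unitary bundle map, $\pi$ is induced from a unitary representation $\rho_0$ of $\tilde\Gamma$, of dimension $\operatorname{rank}E$. That is, $\pi(\tilde g)$ has field $\rho_0(\tilde c(\tilde g,x))$. So for every $\tilde g$ and almost every $x$,
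$$\|\rho_0(\tilde c(\tilde g,x))J(x)-J(gx)\varphi(c(g,x))\|\le C\varepsilon\,\ell(\tilde g).$$

By Fubini's theorem we can fix $x$ such that this holds for almost every $\tilde g$, and such that $j=J(x)$ is $C\varepsilon$-unitary. The bijection
$$X\times\tilde\Gamma\to\tilde G,\qquad(y,\tilde\gamma)\mapsto\tilde\sigma(y)\tilde\gamma\,\tilde\sigma(x)^{-1}$$
preserves null sets, and $\tilde\Gamma$ is countable. Hence there is a single $y$ such that
$$\|\rho_0(\tilde\gamma)j-J(y)\varphi(\gamma)\|\le C\varepsilon\,(\ell(\tilde\gamma)+2L)\qquad\text{for all }\tilde\gamma\in\tilde\Gamma.$$

Taking $\tilde\gamma=e$ gives $\|j-J(y)\|\le C\varepsilon$. Therefore $\|\rho_0(\tilde\gamma)j-j\varphi(\gamma)\|\le C\varepsilon\,\ell(\tilde\gamma)$ for all $\tilde\gamma$. Lemma 4 finishes the proof. $\square$

## 7. Proof of Theorem 3

The next lemma is also needed for Theorem 1. We write $|v|$ for the length of a vector.

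**Lemma 13.** *Let $\rho$ be a finite-dimensional unitary representation of $\tilde\Gamma$. Suppose $|\rho(\tilde\gamma)v-v|\le\delta$ whenever $\ell(\tilde\gamma)\le6L$. Then every element of $\Pi$ moves $v$ by at most $2\delta$, and every element of $\tilde\Gamma$ moves $v$ by at most $3\delta$.*

*Proof.* If $\tilde b$ lifts $b\in\Lambda$, then $[\tilde b,\tilde g]={}^b\tilde g\cdot\tilde g^{-1}$ does not depend on the lift $\tilde g$ of $g$. So it has length at most $2L$.

Choose $b\in\Lambda$ in an open Weyl chamber, and $t\in N$ sending that chamber to its opposite. Put $\tilde b'=\tilde t\tilde b^{-1}\tilde t^{-1}$ and $\tilde a=\tilde b\tilde b'$. Then $\langle\alpha,a\rangle\ne0$ for every root $\alpha$. Since $[\tilde b,\tilde b']$ is central, for each integer $k$ there is an integer $k'$ with
$$\tilde a^k=\tilde b^k\tilde b'^k[\tilde b,\tilde b']^{k'}=[\tilde b^k,\tilde t]\,[\tilde b^{k'},\tilde b'].$$
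Thus $\ell(\tilde a^k)\le4L$, and so $\ell(\tilde c(\tilde a^k,x))\le6L$ for all $k$ and $x$.

Induce $\rho$ to $\tilde G$ using $\tilde c$, and let $\xi$ be the constant section with value $v$. All powers of $\tilde a$ move $\xi$ by at most $\delta$. So $\xi$ lies within $\delta$ of an $\tilde a$-fixed vector. By Mautner's lemma that vector is fixed by every $\tilde u$, hence by $\tilde G$.

It follows that each $z\in\Pi$ moves $\xi$ by at most $2\delta$. Since $\tilde c(z,x)=z$, it moves $v$ by at most $2\delta$. Finally, every element of $\tilde\Gamma$ is the product of an element of $\Pi$ and an element of length at most $L$. $\square$

*Proof of (a).* Take $\rho$ from Theorem 2. Let $p$ be the projection onto the $\Pi$-fixed vectors. By (D), $p$ is the average of $\rho(z)$ over a fixed set of representatives of the finite group $\Pi/\Pi^m$. So $\|1-p\|\le C(G,m)\varepsilon$.

The formula $\psi(\gamma)=p\rho(\tilde\gamma)+1-p$ defines a representation of $\Gamma$, and $\|\psi(\gamma)-\rho(\tilde\gamma)\|\le2\|1-p\|$. Now choose $\tilde\gamma$ with $\ell(\tilde\gamma)\le L$ and apply Theorem 2. $\square$

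*Proof of (b).* A continuous homogeneous quasimorphism is conjugation invariant, so it vanishes on every $\tilde u$. Its absolute value is therefore bounded by a multiple of $\ell$. By (E2), the set
$$B=\{z\in\Pi:\ell(z)\le7L\}$$
is finite.

The characters of $\Pi$ occurring in finite-dimensional unitary representations of $\tilde\Gamma$ form a subgroup of the compact dual group of $\Pi$. This subgroup is infinite, because (D) fails. So there are representations $\rho_k:\tilde\Gamma\to\mathrm U(n_k)$ in which $\Pi$ acts by scalar characters $\chi_k\ne1$, with $\chi_k\to1$ pointwise.

Choose lifts $s(\gamma)$ of length at most $L$, and put $\varphi_k=\rho_k\circ s$. Its operator norm defect is at most $\eta_k=\max_{z\in B}|\chi_k(z)-1|$, and $\eta_k\to0$. Discard the terms with $\eta_k>1/4$.

Suppose a representation $\psi:\Gamma\to\mathrm U(d)$ violates the inequality in (b). Let $\tilde\Gamma$ act on $d\times n_k$ matrices by $x\mapsto\psi(\gamma)x\rho_k(\tilde\gamma)^{-1}$, and let $v$ be the standard inclusion. Elements of length at most $6L$ have the form $zs(\gamma)$ with $z\in B$. So they move $v$ by at most $\frac34|v|$ in Hilbert–Schmidt norm.

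Lemma 13 now gives $|\chi_k(z)-1|\le3/2$ for all $z\in\Pi$. But every nontrivial subgroup of the circle contains a point at distance at least $\sqrt3$ from $1$. This is a contradiction. $\square$

## 8. Proof of Theorem 1

We first show how to extract a permutation action from a compact group that nearly preserves a finite set.

**Lemma 14.** *Let a compact group $K$ act continuously by isometries on a Euclidean space. Let $q_1,\dots,q_d$ be points at mutual distance $\sqrt2$. Suppose that for each $k\in K$, all but at most $\kappa$ of the points $kq_i$ lie within $1/10$ of $\{q_1,\dots,q_d\}$.*

*Then there are a finite $K$-set $Y$, a set $I\subset\{1,\dots,d\}$ and an injection $\iota:I\to Y$ with*
$$d-|I|\le3\kappa,\qquad|Y\setminus\iota(I)|\le6\kappa,$$
*such that $k\iota(i)=\iota(j)$ whenever $i,j\in I$ and $|kq_i-q_j|\le1/10$.*

*Proof.* Let $\mu$ be the Haar average of the translates of counting measure on $\{q_i\}$. It is $K$-invariant and has mass $d$. Every ball of radius $1/2$ has measure at most $1$.

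Write $B(v)$ for the closed ball of radius $1/10$ about $v$, and put
$$\Omega=\{v:\mu(B(v))\ge2/3\}.$$
Suppose $v,v'\in\Omega$ and $|v-v'|\le2/5$. Then $B(v)$ and $B(v')$ lie in a ball of radius $1/2$, so they meet. Hence $|v-v'|\le1/5$. It follows that being at distance at most $1/5$ is a $K$-invariant equivalence relation on $\Omega$. Let $Y$ be the set of its classes.

Let $I=\{i:q_i\in\Omega\}$, and let $\iota(i)$ be the class of $q_i$. The map $\iota$ is injective and has the stated equivariance. By hypothesis,
$$\sum_i\big(1-\mu(B(q_i))\big)\le\kappa,$$
and all terms are nonnegative. So $d-|I|\le3\kappa$, and the balls $B(q_i)$ with $i\in I$ have total measure at least $d-4\kappa$.

Balls about representatives of the remaining classes are disjoint from these balls and from one another. Each has measure at least $2/3$, so there are at most $6\kappa$ of them. $\square$

*Proof of Theorem 1.* Regard the $\varphi(\gamma)$ as permutation matrices. Their defect in the unnormalized Hilbert–Schmidt norm is at most $\sqrt{2\varepsilon n}$. Theorem 2 gives $d$ with $n\le d\le n+C\varepsilon n$ and a representation $\rho:\tilde\Gamma\to\mathrm U(d)$ such that
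$$\|\rho(\tilde\gamma)-\varphi(\gamma)\|_{\rm HS}^2\le C\varepsilon n\,\ell(\tilde\gamma)^2.$$
Here $\varphi(\gamma)$ has been extended by fixed points.

Let $q_i$ be the projection onto the $i$-th coordinate line. Let $\mathrm U(d)$ act by conjugation on the Euclidean space of Hermitian matrices, with the Hilbert–Schmidt norm. For unit vectors $\xi,\eta$ we have $|\xi\xi^*-\eta\eta^*|^2\le2|\xi-\eta|^2$. Hence
$$\sum_i|\rho(\tilde\gamma)\cdot q_i-q_{\varphi(\gamma)i}|^2\le C\varepsilon n\,\ell(\tilde\gamma)^2.\tag{3}$$

*Step 1. All of $\rho(\tilde\Gamma)$ nearly preserves $\{q_i\}$.* For $u\in\mathrm U(d)$ put
$$\omega(u)=\sum_i\min_j|u\cdot q_i-q_j|^2=2\sum_i\Big(1-\max_j|u_{ji}|^2\Big).$$
The tensor $\tau=\sum_iq_i\otimes q_i$ satisfies
$$|u\cdot\tau-\tau|^2=2\sum_i\Big(1-\sum_j|u_{ji}|^4\Big).$$
If $M_i=\max_j|u_{ji}|^2$, then $M_i^2\le\sum_j|u_{ji}|^4\le M_i$. Therefore
$$\omega(u)\le|u\cdot\tau-\tau|^2\le2\omega(u).$$

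By (3), elements of length at most $6L$ move $\tau$ by at most $C\sqrt{\varepsilon n}$. By Lemma 13, so do all elements of $\tilde\Gamma$, with a larger $C$. Thus $\omega\le C\varepsilon n$ on the compact group $K=\overline{\rho(\tilde\Gamma)}$.

*Step 2. An action of $\tilde\Gamma$.* By Markov's inequality, Lemma 14 applies to $K$ with $\kappa\le C\varepsilon n$. It gives a finite $\tilde\Gamma$-set $Y$ and an injection $\iota:I\to Y$. By (3), for every $\tilde\gamma$,
$$\tilde\gamma\,\iota(i)=\iota(\varphi(\gamma)i)\quad\text{for all but }C\varepsilon n\,\ell(\tilde\gamma)^2\text{ indices }i.\tag{4}$$
The exceptions include the indices for which either side is undefined.

*Step 3. An action of $\Gamma$.* The defect bound for $\gamma=\gamma'=e$ shows that $\varphi(e)$ moves at most $\varepsilon n$ points. Apply (4) to a finite generating set of $\Pi$. It shows that the set $Y_0$ of $\Pi$-fixed points omits at most $C\varepsilon n$ points of $Y$. Since $\Pi$ is normal, $Y_0$ is a $\Gamma$-set.

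Let $I_0=\{i\in I:i\le n,\ \iota(i)\in Y_0\}$, so that $n-|I_0|\le C\varepsilon n$. Identify $I_0$ with its image in $Y_0$, and adjoin the elements of $\{1,\dots,n\}\setminus I_0$ as fixed points.

The resulting $\Gamma$-set contains $\{1,\dots,n\}$ and has at most $(1+C\varepsilon)n$ points. By (4), applied to lifts of length at most $L$, each $\gamma$ acts as $\varphi(\gamma)$ on all but $C\varepsilon n$ points of $\{1,\dots,n\}$. $\square$

## 9. Finite index overgroups

**Proposition 15.** *Let $\Delta$ contain $\Gamma$ with finite index. Then the conclusion of Theorem 1 holds for $\Delta$. If $\Gamma$ satisfies (D), so does the conclusion of Theorem 3(a). The constants do not depend on the index.*

*Proof.* Let $\varphi:\Delta\to\mathrm U(n)$ have defect at most $\varepsilon$. Suppose a representation $\psi:\Gamma\to\mathrm U(d)$ satisfies $\|v^*\psi(\gamma)v-\varphi(\gamma)\|\le\delta$ on $\Gamma$, where $v$ is the standard inclusion.

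Let $t_1,\dots,t_k$ represent $\Delta/\Gamma$, and let $\theta$ be the induced representation of $\Delta$ on $(\mathbb C^d)^k$. Define an isometry by $V\xi=k^{-1/2}(v\varphi(t_i)^*\xi)_i$. Then
$$V^*\theta(g)V=\frac1k\sum_i\varphi(t_{gi})\,v^*\psi(t_{gi}^{-1}gt_i)v\,\varphi(t_i)^*,$$
and each summand is within $\delta+2\varepsilon$ of $\varphi(g)$.

The proof of Lemma 7 applies with $X$ a point, $H=\Delta$ and $\Phi=\varphi$. Together with Lemma 4, it gives a representation of $\Delta$ of dimension $d'\ge n$. Both $\nu(d'-n)$ and its uniform distance from $\varphi\oplus1$ are $O(\delta+\varepsilon)$. This proves the unitary statement.

For permutations, start from the action of $\Gamma$ given by Theorem 1, and apply the construction above in Hilbert–Schmidt norm. We obtain a representation of $\Delta$ satisfying (3) with right side $C\varepsilon n$. Steps 2 and 3 of §8 then apply, with $\Pi$ trivial. $\square$

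## References

[AM] N. Avni, C. Meiri, *Conjugacy width in uniform higher rank arithmetic groups*, arXiv:2304.13173.

[BC] O. Becker, M. Chapman, *Stability of approximate group actions: uniform and probabilistic*, J. Eur. Math. Soc. 25 (2023).

[Bh] R. Bhatia, *Matrix Analysis*, Springer, 1997.

[Bo] A. Borel, *Linear Algebraic Groups*, 2nd ed., Springer, 1991.

[BIW] M. Burger, A. Iozzi, A. Wienhard, *Surface group representations with maximal Toledo invariant*, Ann. of Math. 172 (2010).

[BM] M. Burger, N. Monod, *Bounded cohomology of lattices in higher rank Lie groups*, J. Eur. Math. Soc. 1 (1999).

[BOT] M. Burger, N. Ozawa, A. Thom, *On Ulam stability*, Israel J. Math. 193 (2013).

[CHP] G. Conant, E. Hrushovski, A. Pillay, *Compactifications of pseudofinite and pseudo-amenable groups*, arXiv, 2023.

[DK] D. Damjanović, A. Katok, *Periodic cycle functionals and cocycle rigidity for certain partially hyperbolic $\mathbb R^k$ actions*, Discrete Contin. Dyn. Syst. 13 (2005).

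[DOT] M. De Chiffre, N. Ozawa, A. Thom, *Operator algebraic approach to inverse and stability theorems for amenable groups*, Mathematika 65 (2019).

[De] P. Deligne, *Extensions centrales non résiduellement finies de groupes arithmétiques*, C. R. Acad. Sci. Paris 287 (1978).

[EK] D. Echtler, H. Kammeyer, *Bounded cohomology is not a profinite invariant*, arXiv:2305.18904.

[GLMR] L. Glebsky, A. Lubotzky, N. Monod, B. Rangarajan, *Asymptotic cohomology and uniform stability for lattices in semisimple groups*, arXiv:2301.00476.

[Ka] D. Kazhdan, *On ε-representations*, Israel J. Math. 43 (1982).

[Ma] G. Margulis, *Discrete Subgroups of Semisimple Lie Groups*, Springer, 1991.

[MS] N. Monod, Y. Shalom, *Cocycle superrigidity and bounded cohomology for negatively curved spaces*, J. Differential Geom. 67 (2004).

[Mo] C. Moore, *Group extensions of p-adic and adelic linear groups*, Publ. Math. IHÉS 35 (1968).

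[PRa] G. Prasad, M. S. Raghunathan, *Topological central extensions of semi-simple groups over local fields I, II*, Ann. of Math. 119 (1984).

[PR1] G. Prasad, A. Rapinchuk, *Computation of the metaplectic kernel*, Publ. Math. IHÉS 84 (1996).

[PR2] G. Prasad, A. Rapinchuk, *Developments on the congruence subgroup problem after the work of Bass, Milnor and Serre*, in Collected Papers of John Milnor V, AMS, 2010.

[Ra] M. S. Raghunathan, *Torsion in cocompact lattices in coverings of Spin(2,n)*, Math. Ann. 266 (1984).

[St] R. Steinberg, *Lectures on Chevalley Groups*, Yale University, 1968.

[Va] V. S. Varadarajan, *Geometry of Quantum Theory*, 2nd ed., Springer, 1985.
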